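\documentclass[12pt]{amsart}
\usepackage{amssymb}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\TT{{\mathbb T}}
\def\GG{{\mathbb G}}
\def\T{{\mathsf T}}
\def\M{{\mathrm M}}
\def\cB{{\mathcal B}}
\def\cD{{\mathcal D}}
\def\cF{{\mathcal F}}
\def\cL{{\mathcal L}}
\def\cN{{\mathcal N}}
\def\cS{{\mathcal S}}
\def\cT{{\mathcal T}}
\def\cV{{\mathcal V}}
\def\bk{{\mathbf k}}
\def\<{\langle}
\def\>{\rangle}
\def\size{\operatorname{size}}
\def\dist{\operatorname{dist}}
\def\Var{\operatorname{Var}}

\title{Weighted jump and variation bounds for bilinear averages}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For $p_1,p_2>1$ with $1/r=1/p_1+1/p_2\ge1$, we show that bilinear averages and truncated bilinear Hilbert transforms satisfy the endpoint jump inequality from $L^{p_1}\times L^{p_2}$ to $L^r$, and $\varrho$-variation bounds for every $\varrho>2$. We also obtain sparse and weighted versions. This extends variational results known for $r>2/3$ down to $r>1/2$. The proof combines phase plane analysis relative to almost periodic weights with a L\'epingle inequality for wave packets.
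\end{abstract}
\maketitle

\section{Introduction}

Let $f,g$ be bounded functions with compact support in $\R$. For $u>0$, let $T_u(f,g)(x)$ denote either of
$$\frac1u\int_0^u f(x+s)g(x-s)\,ds,\qquad \int_{|s|>u}f(x+s)g(x-s)\,\frac{ds}s .$$
The first family models the averages in Bourgain's double recurrence theorem \cite{Bo}. The second consists of the truncations of the bilinear Hilbert transform \cite{LT}. Their fluctuations are measured by the variation
$$V^\varrho(f,g):=\sup_{n,\,u_0<\dots<u_n}\Big(\sum_{k=1}^n|T_{u_k}(f,g)-T_{u_{k-1}}(f,g)|^\varrho\Big)^{1/\varrho},$$
and more finely by the jump count $\cN_\varepsilon(f,g)(x)$. This is the largest number of non-overlapping intervals $[u,u']$ with $|T_{u'}(f,g)(x)-T_u(f,g)(x)|>\varepsilon$.

Write $\<f\>_{p,I}=(|I|^{-1}\int_I|f|^p)^{1/p}$, omitting $p$ when $p=1$, and $\M_pf(x)=\sup_{I\ni x}\<f\>_{p,I}$. A weight $w$ is in the reverse H\"older class $RH_\kappa$, $1<\kappa\le\infty$, if $\<w\>_{\kappa,I}\le C\<w\>_I$ for all intervals $I$. Our results are the following.

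\begin{theorem}\label{t.cor}
Let $1<p_1,p_2<\infty$ and $1/r=1/p_1+1/p_2\ge1$. For every $\varrho>2$,
$$\sup_{\varepsilon>0}\big\|\varepsilon\,\cN_\varepsilon(f,g)^{1/2}\big\|_{r}+\|V^\varrho(f,g)\|_r\le C\|f\|_{p_1}\|g\|_{p_2},$$
where $C$ depends only on $p_1,p_2,\varrho$.
\end{theorem}

Theorem~\ref{t.cor} is a special case of a weighted inequality.

\begin{theorem}\label{t.main}
Let $1<p<\infty$, $0<r<\infty$ and $w\in RH_\kappa$, where $\kappa'\max(1,r)<2p/(p+1)$. For every $\varrho>2$,
$$\sup_{\varepsilon>0}\big\|\varepsilon\,\cN_\varepsilon(f,g)^{1/2}\big\|_{L^r(w)}+\|V^\varrho(f,g)\|_{L^r(w)}\le C\|\M_pf\cdot\M_pg\|_{L^r(w)},$$
where $C$ depends only on $w$ and the exponents.
\end{theorem}

If moreover $1/r=1/p_1+1/p_2$, $p<p_1,p_2<\infty$ and $w\in A_{\min(p_1,p_2)/p}$, the right side is at most $C\|f\|_{L^{p_1}(w)}\|g\|_{L^{p_2}(w)}$. Theorem~\ref{t.cor} is the case $w\equiv1$, $\kappa=\infty$.

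Lacey \cite{La} proved the maximal inequalities for $r>2/3$. Oscillation estimates are due to Demeter \cite{De}, and variation estimates for large $\varrho$ to Do, Oberlin and Palsson \cite{DOP}. The closest results to ours are those of Becker--Durcik \cite{BD} and Zeng--Fan \cite{ZF}, which reach all $\varrho>2$ when $r>2/3$. Sparse and weighted bounds for the bilinear Hilbert transform itself are in Culiuc--Di Plinio--Ou \cite{CDO}. For $r=2/3$ see \cite{Hu}, and for an account of the range $1/2<r\le2/3$ see \cite{AG}.

The new points here are the range $1/2<r\le2/3$ and the weights. The condition $\varrho>2$ is needed already for linear averages (cf.\ \cite{JSW}). Our estimates contain the maximal inequalities, but cannot be recovered from them by interpolation with \cite{ZF}: that would give a variation exponent tending to infinity as $r\to1/2$.

The proof has two parts, which have analogues in Do and Lacey's treatment of weighted variational Walsh--Fourier series \cite{DL}. The first is to carry out selection and tree estimates relative to a weight, with a positive estimate doing the work of $L^2$ orthogonality. The second is a L\'epingle inequality \cite{Le}, obtained from stopping times and random signs, which handles the variation on each tree. In \cite{DL} the weight is given, and the positive estimate is a sharp function bound. Here we build almost periodic weights out of $f$ and $g$. The positive estimate is Lemma~\ref{l.sift}, which rests on the sifting argument of Kelley and Meka \cite{KM} (see also \cite{BS}) and the almost periodicity of Croot--Sisask \cite{CS} and Sanders \cite{Sa}. It replaces the Hausdorff--Young inequality, which is the source of the exponent $2/3$. The L\'epingle inequality is Lemma~\ref{l.lep}.

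We do not treat $p_1=1$ or $p_2=1$, and we do not claim that the condition on $w$ is optimal.

\section{Wave packets and tents}

Fix a real even Schwartz function $\phi\ne0$ with $\widehat\phi\ge0$ supported in $(-2^{-16},2^{-16})$, and let $\phi_t=t^{-1}\phi(\cdot/t)$. On $X=\R\times\R\times(0,\infty)$, with Lebesgue measure, let
$$Ff(y,\eta,t)=\int f(x)e^{i\eta(y-x)}\phi_t(y-x)\,dx .$$
Define $G_1f$, $G_2f$, $G_3f$ by replacing $\eta$ with $\eta+1/t$, $\eta-1/t$, $-2\eta$, respectively. The \emph{tent} of height $s$ is
$$\T=\T(x,\xi,s)=\{(y,\eta,t):\ |y-x|\le s-t,\ |\eta-\xi|\le10/t\}.$$
Let $\T^1,\T^2,\T^3$ be the disjoint subsets of $\T$ on which, respectively, $t(\eta-\xi)+1$, $t(\eta-\xi)-1$, $2t(\eta-\xi)$ has modulus at most $2^{-8}$. For a function $\Gamma$ on $X$ and $i=1,2,3$, set
$$\size_i(\Gamma)=\sup_{\T}\Big[\Big(\frac1s\int_{\T\setminus\T^i}|\Gamma|^2\Big)^{1/2}+\sup_\T|\Gamma|\Big],\qquad \Gamma^*(\tau)=\inf_Y\size_i(\Gamma1_{X\setminus Y}).$$
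The infimum is over countable unions $Y$ of tents of total height at most $\tau$. The index $i$ will be clear from the context. The embedding theorem of Do and Thiele \cite[Theorem 5.1]{DT} states, after the above substitutions in $\eta$, that
\begin{equation}\label{e.DT}
\size_i(G_if)\lesssim\|f\|_\infty,\qquad (G_if)^*(\tau)\lesssim\tau^{-1/2}\|f\|_2 .
\end{equation}
If $\Gamma_1,\dots,\Gamma_n$ have disjoint supports, the definitions give
\begin{equation}\label{e.disjoint}
\Big(\sum_k\Gamma_k\Big)^*(n\tau)\lesssim\sqrt n\,\max_k\Gamma_k^*(\tau),\qquad\tau\ge0 .
\end{equation}
We use the outer H\"older inequality of \cite{DT} in the following form.

\begin{lemma}\label{l.holder}
Suppose that $\size_i(\Gamma_i)<\infty$ for each $i$, and that $\Gamma_1^*(\tau)\to0$ as $\tau\to\infty$. Then
$$\int_X|\Gamma_1\Gamma_2\Gamma_3|\lesssim\int_0^\infty\Gamma_1^*\Gamma_2^*\Gamma_3^*\,d\tau,\qquad\int_X|\Gamma_1\Gamma_2|^2\lesssim\int_0^\infty(\Gamma_1^*\Gamma_2^*)^2\,d\tau .$$
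\end{lemma}

\begin{proof}
Since the $\T^i$ are disjoint, $\int_\T|\Gamma_1\Gamma_2\Gamma_3|\lesssim s\prod_i\size_i(\Gamma_i)$. For $k\in\Z$, let $Y_k$ have total height at most $3\cdot2^k$ and realize all three $\Gamma_i^*(2^k)$ up to an arbitrarily small error. The integral over $Y_{k+1}\setminus Y_k$ is then $\lesssim2^k\prod_i\Gamma_i^*(2^k)$, up to that error. The integral over $Y_{k}$ tends to $0$ as $k\to-\infty$, and $\Gamma_1$ vanishes outside $\bigcup_{k\ge k_0}Y_k$ for every $k_0$. Sum over $k$. The second inequality is proved in the same way.
\end{proof}

Let $\bar t$ be the largest power of $2$ not exceeding $t$. The sharp cutoffs in $T_u$ lead to shifted wave packets, as in \cite{BD}.

\begin{lemma}\label{l.shift}
Let $m\ge0$, $|v|\le1$ and $\widetilde\Gamma(y,\eta,t)=\Gamma(y+v2^m\bar t,\eta,t)$. Then $\widetilde\Gamma^*(C(1+m)\tau)\lesssim(1+m)\Gamma^*(\tau)$ for all $\tau\ge0$.
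\end{lemma}

\begin{proof}
Shift $\T(x,\xi,s)$ in either direction. The part with $t\le2^{-m}s$ stays in $\T(x,\xi,3s)$. Each of the remaining $O(1+m)$ values of $\bar t$ contributes a subset of a translate of $\T(x,\xi,s)$. Apply this covering both to the tents in $Y$ and to the tents that define the size.
\end{proof}

\section{Discretization}\label{s.disc}

For $N\ge1$ let $\cV_N(f,g)=\sup\sum_{k=1}^N|T_{u_k'}(f,g)-T_{u_k}(f,g)|$, where the supremum is over $0<u_1\le u_1'\le u_2\le\dots\le u_N'$. A family of intervals is \emph{sparse} if its members $Q$ have pairwise disjoint subsets $E_Q$ with $|E_Q|\ge|Q|/2$. Theorem~\ref{t.main} will follow from the next estimate.

\begin{theorem}\label{t.sparse}
Let $1<p<\infty$ and $2p'<q<\infty$. For all $N$ and all $h\ge0$,
$$\int\cV_N(f,g)\,h\le C_{p,q}\sqrt N\sup_{\cS\ \mathrm{sparse}}\ \sum_{Q\in\cS}|Q|\<f\>_{p,Q}\<g\>_{p,Q}\<h\>_{q,Q}.$$
\end{theorem}

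\begin{proof}[Proof of Theorem~\ref{t.main} using Theorem~\ref{t.sparse}]
Choose $s>s_1>\max(1,r)$ with $s\kappa'<2p/(p+1)$, and let $q'=s\kappa'$. Then $q>2p'$ and $1/q=1/s'+1/(s\kappa)$. By H\"older's inequality and $RH_\kappa$,
$$|Q|\<w1_E\>_{q,Q}\lesssim w(Q)\big(w(E\cap Q)/w(Q)\big)^{1/s'} .$$
Also $w(Q)\lesssim w(E_Q)$, since $w\in A_\infty$. Put $\Phi=\M_pf\cdot\M_pg$, let $E$ be a bounded subset of $\{\cV_N>\mu\sqrt N,\ \Phi\le\mu\}$, and take $h=w1_E$. Only intervals that meet $E$ contribute. With $\M_w$ the maximal operator for the measure $w\,dx$, we get
$$\mu\,w(E)\lesssim\int\min(\Phi,\mu)(\M_w1_E)^{1/s'}w\lesssim\|\min(\Phi,\mu)\|_{L^{s_1}(w)}w(E)^{1/s_1'} .$$
Therefore, uniformly in $N$,
\begin{equation}\label{e.distr}
w(\{\cV_N>\mu\sqrt N\})\lesssim\mu^{-s_1}\int\min(\Phi,\mu)^{s_1}w .
\end{equation}
If $\varepsilon\cN_\varepsilon^{1/2}>\mu$, then $\cV_N>\mu\sqrt N$ for $N=\lfloor\mu^2/\varepsilon^2\rfloor+1$. Integrating \eqref{e.distr} against $\mu^{r-1}d\mu$ gives the jump inequality. It also gives $\|\cV_N\|_{L^r(w)}\lesssim\sqrt N\|\Phi\|_{L^r(w)}$. The $N$th largest increment in any partition is at most $\cV_N/N$, so $V^\varrho\le\sum_{l\ge0}2^{l/\varrho-l}\cV_{2^l}$. This is summable for $\varrho>2$.
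\end{proof}

\subsection{The model forms}
We may assume that $f,g\ge0$, that $h$ is bounded with compact support, and that the $u_k,u_k'$ lie in a fixed finite set. Write $K_u$ for the kernel of $T_u$. After linearization, we must bound $\iint f(x+s)g(x-s)h(x)K(x,s)\,dx\,ds$, where
$$K(x,\cdot)=\sum_{k=1}^N\epsilon_k(x)\big(K_{u_k'(x)}-K_{u_k(x)}\big),\qquad\epsilon_k(x)=\pm1 .$$
Fourier inversion gives
\begin{multline}\label{e.eta}
\int G_1f(y+\tau,\eta,t)\,G_2g(y-\tau,\eta,t)\,G_3h(y,\eta,t)\,d\eta\\
=2\pi\iint f(x+s)g(x-s)h(x)\,e^{2i(\tau-s)/t}\\
\times\phi_t(y+\tau-x-s)\phi_t(y-\tau-x+s)\phi_t(y-x)\,dx\,ds .
\end{multline}
After integration in $y$ the kernel becomes $2\pi t^{-2}\Psi((s-\tau)/t)$, where $\Psi(s)=e^{-2is}\int\phi(y-s)\phi(y+s)\phi(y)\,dy$. The function $\widehat\Psi$ is nonnegative and supported near $-2$. Choose a real even Schwartz function $\psi$ with $\widehat\psi=1$ on $[1/2,3]$ and $\widehat\psi=0$ near $0$. Then, in $L^2(ds)$,
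$$K(x,s)=C\operatorname{Re}\int_0^\infty\!\!\int\big(K(x,\cdot)*\psi_{\bar t}\big)(\tau)\,t^{-2}\Psi\Big(\frac{s-\tau}t\Big)\,d\tau\,dt .$$
Write $\bar t=2^j$ and $\tau=2^{m+j}v$, with $|v|\le1$ if $m=0$ and $1/2<|v|\le1$ if $m\ge1$. Fix $m$, and set
$$c_{j,v}(x)=2^{m+j}\big(K(x,\cdot)*\psi_{2^j}\big)(2^{m+j}v)$$
for these $v$, and $c_{j,v}=0$ for other $v$. Let $\Var c_v=\sup_j|c_{j,v}|+\sum_j|c_{j+1,v}-c_{j,v}|$. We claim that, after division by an absolute constant,
\begin{equation}\label{e.c}
|c_{j,v}(x)|\le1,\qquad\Var c_v(x)\le N,\qquad\int\Var c_v(x)\,dv\le2^{-m}N .
\end{equation}

Indeed, with $\Omega(u,\tau)=K_u*\psi(\tau)$ we have
$$c_{j,v}=2^m\sum_k\epsilon_k\big[\Omega(2^{-j}u_k',2^mv)-\Omega(2^{-j}u_k,2^mv)\big].$$
Let $\chi(\tau)=(1+|\tau|)^{-10}$. For both kernels, differentiation gives $|\partial_u\Omega|\lesssim\chi(\tau)$ if $u\le1$, and $|\partial_u\Omega|\lesssim u^{-1}\chi(|\tau|-u)+u^{-2}\chi(\tau)$ if $u\ge1$. Thus $\int|\partial_u\Omega|\,du\lesssim(1+|\tau|)^{-1}$. This proves the first two bounds, and shows that $c_{j,v}\to0$ as $j\to\infty$.

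The kernel $K_u-K_{u/2}$ has mean zero, support in $[-u,u]$, and total variation $O(1/u)$. So the integral of $|\Omega(u,\tau)-\Omega(u/2,\tau)|$ over the range of $\tau$ attached to $m$ is $O(1/u)$ if $u\ge2^{m-3}$, and $O(u2^{-4m})$ otherwise. Summing over a dyadic sequence of $u$ proves the third bound.

By a limiting argument we may restrict $(y,t)$ to a compact set. We now use random grids, as in \cite{NTV}. Let $Q_0$ have length $2^{k_0}$, with $k_0$ large, and let its centre be uniform in $[-2^{k_0-2},2^{k_0-2}]$. Dyadic intervals are those obtained from $Q_0$ by bisection. Put $\ell=2^m\bar t$, and let $I(y,t)$ be the dyadic interval of length $256\ell$ containing $y$. Call $(y,t)$ \emph{good} if
$$\dist(y,\R\setminus J)\ge\sqrt{\ell|J|}\quad\text{for all dyadic }J\supseteq I(y,t).$$
The probability that this fails is at most $\sum_{k\ge8}2\cdot2^{-k/2}<1/2$.

Let $\cD(Q)$ be the family of dyadic subintervals of $Q$ that are at least as long as the shortest $I(y,t)$. For $\cF\subset\cD(Q_0)$, let $X(\cF)$ be the set of $(y,\eta,t)$ with $(y,t)$ good and $I(y,t)\in\cF$. Write $G_1^vf$ and $G_2^vg$ for $G_1f$ and $G_2g$ with $y$ replaced by $y+v\ell$ and $y-v\ell$, and let $G_3^v=G_3$. Define
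$$\Lambda_\cF(f,g,h)=\int_{-1}^1\int_{X(\cF)}\mathsf a(y,t)\,G_1^vf\;G_2^vg\;G_3(hc_{j,v})\,dy\,d\eta\,dt\,dv,\qquad2^j=\bar t .$$
The $m$th term of our form is an average of forms $\Lambda_{\cD(Q_0)}$ with $|\mathsf a|\le2$: divide the indicator of the good points by the probability of being good. From now on $\mathsf a$ is any measurable function with $|\mathsf a|\le2$. Implicit constants are independent of $\mathsf a$, $m$, $N$ and the grid.

Let $\<f\>^*_{p,Q}$ be the maximum of $\<f\>_{p,J}$ over dyadic $J\supseteq Q$. All functions below are supported in $Q_0$.

\begin{lemma}\label{l.young}
We have $|\Lambda_{\{I\}}(f,g,h)|\lesssim|I|\<f\>^*_I\<g\>^*_I\|h\|_\infty$. If $\cF\subset\cD(Q)$, $1\le p,q\le\infty$ and $2/p+1/q\le2$, then
$$|\Lambda_\cF(f,g,h)-\Lambda_\cF(f1_Q,g1_Q,h1_Q)|\lesssim2^{-m}|Q|\<f\>^*_{p,Q}\<g\>^*_{p,Q}\<h\>^*_{q,Q}.$$
\end{lemma}

\begin{proof}
Let $y_\pm=y\pm v\ell$. The expression \eqref{e.eta} is at most $Ct^{-1}\|h\|_\infty(|f|*|\phi_t|)(y_+)(|g|*|\phi_t|)(y_-)$. Use $y_\pm$ as variables in place of $(y,v)$. These points are at distance at least $\frac12\sqrt{\ell|J|}$ from the complement of every $J\supseteq I$, and the first bound follows.

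For the second, lower the exponents until their reciprocals sum to $2$, and apply Young's inequality to \eqref{e.eta}. By goodness, $\|f\phi_t(y_+-\cdot)\|_p\lesssim t^{-1}|Q|^{1/p}\<f\>^*_{p,Q}$, with an extra factor $(t/|Q|)^{10}$ if $f$ vanishes on $Q$. The same holds for $g$ and $h$. Integrate over $y\in Q$ and $t\le2^{-m}|Q|$.
\end{proof}

The main estimate is the following.

\begin{proposition}\label{p.main}
Let $P\ge1$ be an integer, $\lambda\ge\lambda_0(P)$ and $2^m\le\lambda^P$. Let $0\le f,g\le1_Q$ and $|h|\le1_Q$. Suppose that $\<f\>_Q\le\delta_1\le1$, $\<g\>_Q\le\delta_2\le1$ and $\delta_1\delta_2\ge\lambda^{-P}$. There is a set $E\subset Q$ with $|E|\le6|Q|/\lambda$ such that
$$|\Lambda_\cF(f,g,h)|\le\lambda^{10}\sqrt N\,\delta_1\delta_2|Q|$$
for every $\cF\subset\cD(Q)$ none of whose members is contained in $E$.
\end{proposition}

We also need a cruder bound, proved at the end of Section~\ref{s.lep}. If $|f|,|g|,|h|\le1_Q$, $\cF\subset\cD(Q)$ and $M\ge2^{m+1}$, then
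\begin{equation}\label{e.crude}
|\Lambda_\cF(f,g,h)|\lesssim\sqrt N|Q|\big(2^{-m/2}\<h\>_{2,Q}\log^7M+M^{-10}\big).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t.sparse} using Proposition~\ref{p.main}]
Fix $Q$, restrict $f,g,h$ to $Q$, and normalize $\<f\>_{p,Q}=\<g\>_{p,Q}=\<h\>_{q,Q}=1$. Splitting by level sets, write $f=\sum_{k\ge0}2^kf^{(k)}$ with $0\le f^{(k)}\le1$, and likewise for $g$ and $h$. The averages of $f^{(k_1)}$, $g^{(k_2)}$, $h^{(k_3)}$ are bounded by numbers $\delta_1\sim2^{-k_1p}$, $\delta_2\sim2^{-k_2p}$, $\delta_3\sim2^{-k_3q}$ in $(0,1]$. For each triple, apply Proposition~\ref{p.main} with $\lambda=C_0(2^m/\delta_1\delta_2\delta_3)^{1/P}$, and \eqref{e.crude} with $M=2\lambda^P$.

Let $E$ be the union of all the exceptional sets, together with the sets where the dyadic maximal function of $f^p$, $g^p$ or $h^q$ exceeds $20$. For $C_0$ large, $|E|\le|Q|/2$. Let $\cF$ consist of the members of $\cD(Q)$ not contained in $E$. Choose $2/q<\vartheta<1/p'$. A geometric mean of the two bounds gives
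$$|\Lambda_\cF(f^{(k_1)},g^{(k_2)},h^{(k_3)})|\lesssim\lambda^{10}\sqrt N|Q|(\delta_1\delta_2)^{1-\vartheta}(2^{-m}\delta_3)^{\vartheta/2}.$$
Since $p(1-\vartheta)>1$ and $q\vartheta>2$, for large $P$ we can multiply by $2^{k_1+k_2+k_3}$ and sum. Thus $|\Lambda_\cF(f,g,h)|\lesssim2^{-cm}\sqrt N|Q|$ for some $c>0$.

For each maximal dyadic $Q'\subset E$, Lemma~\ref{l.young} lets us restrict the three functions to $Q'$ in $\Lambda_{\cD(Q')}$, at a cost $O(2^{-m}|Q'|)$. Iterating from $Q=Q_0$ produces a sparse family. Finally, sum over $m$.
\end{proof}

\section{Decomposition of the functions}

Fix a dyadic interval $Q$. A family $\cL\subset\cD(Q)$ is \emph{convex} if $I\subset J\subset I'$ with $I,I'\in\cL$ implies $J\in\cL$. A \emph{tree} is a convex family with a largest member, its \emph{top}. A convex family is a union of trees with disjoint tops. Let $\cB(\cL)$ be the partition of $Q$ into the maximal dyadic intervals that contain no member of $\cL$. Cutting each of them into $2^m$ equal parts gives $\cB_m(\cL)$. We write $\hat I$ for the parent of $I$.

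\subsection{Size bounds}
Let $\|f\|_{U^2(B)}$ be the $\ell^4$ norm of the normalized Fourier coefficients of $f$ on $B$. The use of this norm for bilinear averages is suggested by \cite{DKST}. The splitting below is a form of the multi-frequency Calder\'on--Zygmund decomposition; cf.\ \cite{DPO}.

\begin{lemma}\label{l.size}
Let $f$ be bounded and supported in $Q$, and let $\Gamma=1_{X(\cL)}G_i^vf$.

\textup{(i)} If $|\int_Bf(x)e^{-i\xi x}dx|\le\sigma|B|$ for all $\xi\in\R$ and $B\in\cB_m(\cL)$, then $\size_i(\Gamma)\lesssim(1+m)\sigma$.

\textup{(ii)} If $\|f\|_{U^2(B)}\le\mathsf u$ for all $B\in\cB_m(\cL)$, then
$$\Gamma^*(\tau|Q|)\lesssim(1+m)^2\,\mathsf u\,\tau^{-1/4}\log(2+\tau),\qquad\tau>0 .$$
\end{lemma}

\begin{proof}
(i) By Lemma~\ref{l.shift}, it suffices to bound the size of $G_if$ on the shifted copy of $X(\cL)$. By goodness, at any point $(y,\eta,t)$ of that set, each $B\in\cB_m(\cL)$ satisfies
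\begin{equation}\label{e.far}
|B|\le256t\qquad\text{or}\qquad\dist(y,B)\ge\tfrac13\sqrt{t|B|}.
\end{equation}
Fix a tent $\T(x_0,\xi,s)$, and let $\xi'=\xi$ if $i=1,2$ and $\xi'=-2\xi$ if $i=3$. On each $B$, replace $fe^{-i\xi'x}$ by its mean. The resulting function is bounded by $\sigma$, so \eqref{e.DT} handles its contribution.

A Lipschitz function on $B$ that vanishes at the centre is a superposition of exponentials, of total mass at most $C|B|$ times its Lipschitz constant. Hence the remaining contribution to $G_if$ on the tent is at most $C\sigma\mathcal E$, where
\begin{align*}
\mathcal E(y,t)&=\sum_B\Big(\frac{|B|}t\Big)^2\Big(1+\frac{\dist(y,B)}t\Big)^{-20}\\
&\lesssim\int_Q\min\Big(\frac{b(x)}t,\frac t{b(x)}\Big)\Big(1+\frac{|x-y|}t\Big)^{-3}\frac{dx}t .
\end{align*}
Here $b(x)=|B|$ for $x\in B$, and we used \eqref{e.far}. The last expression is $O(1)$. Its integral against $dy\,dt/t$ over $|y-x_0|\le s$, $t\le s$ is $\lesssim\int(1+|x-x_0|/s)^{-2}dx\lesssim s$. This bounds both parts of the size.

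(ii) Let $\sigma=\mathsf u\tau^{-1/4}$. On each $B$, let $f'$ be the part of the Fourier series with coefficients larger than $\sigma$, and let $f''=f-f'$. Then $\|f'\|_2^2\le\mathsf u^4\sigma^{-2}|Q|$, and we apply \eqref{e.DT} and Lemma~\ref{l.shift} to $f'$. If $b_n$ are the coefficients of $f''$ on $B$, then
$$\frac1{|B|}\Big|\int_Bf''e^{-2\pi i\xi x/|B|}dx\Big|\lesssim\sum_n\frac{|b_n|}{1+|n-\xi|}\lesssim\sigma\log(2+\tau).$$
Here we use $|b_n|\le\sigma$ for $|n-\xi|\le\tau$, and H\"older's inequality for the other $n$. Apply (i) to $f''$.
\end{proof}

\subsection{Selection by density}
Give $\TT^d=\R^d/\Z^d$ the maximum norm $\|\cdot\|$.

\begin{definition}
A \emph{cell of rank $d$} is a set $U=\{x:\theta x\in\Omega\}$, where $\theta\in\R^d$ and $\Omega\subset\TT^d$ is Borel. Its enlargement is $U^+=\{x:\dist(\theta x,\Omega)\le e^{-d}\}$. A function $0\le f\le1$ is \emph{$(d,\rho)$-spread} on $I$ if, for all cells of rank $d$,
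$$\int_{I\cap U}f\le\rho|I\cap U^+|+e^{-d}|I| .$$
\end{definition}

A cell of smaller rank is also a cell of rank $d$, with a smaller enlargement. Spreadness passes to smaller nonnegative functions, and is automatic when $\rho\ge1$. Suppose that $\rho\le1$, that $B\subset I$ is an interval, and that $\nu(x)=\Phi(\theta x)$ with $\Phi:\TT^{d-1}\to[0,1]$ $L$-Lipschitz. Then spreadness implies
\begin{equation}\label{e.test}
\int_Bf\nu\le\rho\int_B\nu+(L+5)e^{-d}|I| .
\end{equation}
To see this, detect $B$ with the extra frequency $1/(2|I|)$, and integrate over the level sets of $\Phi$.

The next lemma constructs our weights. Greedy decompositions of this kind are familiar in communication complexity; cf.\ \cite{GLMWZ}.

\begin{lemma}\label{l.select}
Let $\cL$ be convex, $0\le f\le1$, $d\ge1$ and $\rho>0$. There are finitely many intervals $I_\iota\in\cL$, cells $U_\iota$ of rank $d$, and pairwise disjoint sets $C_\iota\subset I_\iota\cap U_\iota$ with the following properties. There are none if $\rho\ge1$.

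\textup{(i)} For each $I\in\cL$, the restriction of $f$ to the complement of $\bigcup_{I_\iota\supseteq I}C_\iota$ is $(d,\rho)$-spread on $I$.

\textup{(ii)} The following weight, with $J$ dyadic, has integral at most $2d\int f$:
$$w(x)=\rho\sum_\iota1_{I_\iota}(x)\Big(e^{-d}+\sup_{x\in J\subset I_\iota}\<1_{U_\iota^+}\>_J\Big).$$
\end{lemma}

\begin{proof}
Go through $\cL$ in order of decreasing length. As long as the remaining part of $f$ violates spreadness on $I$ for some cell $U$, let $C$ be the part of $I\cap U$ not yet removed, and remove it. Then
$$\int_Cf>\rho|I\cap U^+|+e^{-d}|I|,$$
so the process stops. By the weak type $(1,1)$ inequality, the corresponding term of $w$ has integral at most $\rho(d|I\cap U^+|+2e^{-d}|I|)\le2d\int_Cf$.
\end{proof}

\subsection{Selection of layers}
The function in Lemma~\ref{l.select}(i) changes with $I$. We cut $\cL$ into layers on which the changes have small density. This is a stopping time argument of the kind used to extrapolate Carleson measures; cf.\ \cite{HM}.

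Say that $f\ge0$ has \emph{density at most $\rho$ over $\cL$} if $\<f\>_B\le\rho$ for all $B\in\cB(\cL)$. In that case $\<f\>_J\le\rho$ for $J=Q$, and for every dyadic $J\subset Q$ that contains a member of $\cL$.

\begin{lemma}\label{l.layer}
Let $\cL$ be convex, let $f$ have density at most $\rho$ over $\cL$, and let $\lambda>1$. Let $Z_I\subset I$, $I\in\cL$, be sets with $\sum_I1_{Z_I}\le L$. Then $\cL$ splits into convex families $\cL_1,\cL_2,\dots$, whose unions decrease, with the following properties.

\textup{(i)} Let $f_k$ be the restriction of $f$ to the union of the $Z_I$ over the non-maximal $I\in\cL_k$. Then $f_k$ has density at most $2\rho/\lambda$ over $\cL_k$.

\textup{(ii)} If $n_0=\lceil2L\lambda\rceil$, the union of $\cL_{ln_0+1}$ has measure at most $2^{-l}|Q|$.
\end{lemma}

\begin{proof}
The tops of generation $1$ are the maximal members of $\cL$. If $J$ is a top of generation $k$, the tops of generation $k+1$ inside it are the maximal $I\in\cL$ with $I\subsetneq J$ and
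$$\int_{I\cap\bigcup\{Z_{I'}:\ I\subseteq I'\subsetneq J\}}f>\frac\rho\lambda|I| .$$
Let $\cL_k$ consist of the members of $\cL$ that lie in a top of generation $k$ and in no top of generation $k+1$.

If $B\in\cB(\cL_k)$ lies in a top of generation $k$, then $\hat B\in\cL_k$, so $\int_Bf_k\le\rho|\hat B|/\lambda$. On the other $B$ we have $f_k=0$. This proves (i).

Each $Z_{I'}$ is used by tops of only one generation. So the later tops inside a top $J$ have total length at most $(\lambda/\rho)L\int_Jf\le L\lambda|J|$. Hence the measure at least halves every $n_0$ generations.
\end{proof}

\section{The tree estimate}

The following lemma is the substitute for orthogonality.

\begin{lemma}\label{l.sift}
Let $k$ be a large integer, and let $f$ be $(k^{11},\rho)$-spread on $I$, with $\rho\le1$. Let $B\subset I$ be an interval with $|B|\ge e^{-k}|I|$. Let $\nu(x)=\Phi(\theta x)$, where $\Phi:\TT^k\to[0,1]$ is $e^k$-Lipschitz. Then
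$$\|f\nu\|_{U^2(B)}^4\lesssim\frac{\rho^4}{|B|}\int_{|s|\le2|B|}\Big(\frac1{|B|}\int_B\nu(x)\nu(x+s)\,dx\Big)^2ds+e^{-2k}.$$
\end{lemma}

We use Chang's lemma \cite{Ch}, whose proof from Rudin's inequality is valid on $\TT$. Let $\mu_Y$ be the uniform probability measure on $Y\subset\TT$, where $|Y|\ge e^{-L}$ and $L\ge1$. Then there are $O(L)$ integers whose combinations with coefficients $0,\pm1$ include every $n$ with $|\widehat{\mu_Y}(n)|\ge1/2$.

\begin{proof}
Rescale so that $B=[0,1/10]$, and regard $\varphi=f\nu1_B$ as a function on $\TT=[-1/2,1/2)$. Put
$$\mathcal A(s)=\int\varphi(x)\varphi(x+s)\,dx,\qquad R(s)=\int_B\nu(x)\nu(x+s)\,dx .$$
Then $\|f\nu\|^4_{U^2(B)}\lesssim\int\mathcal A^2$. By the pigeonhole principle, the set $B_0=\{|x|\le e^{-3k}:\|\theta x\|\le e^{-3k}\}$ has measure at least $e^{-4k^2}$. Let $\mu_0=1_{B_0}/|B_0|$ and
$$Z(s)^2=\iint\mathcal A(s+x-x')^2\mu_0(x)\mu_0(x')\,dx\,dx' .$$
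We have $\int Z^2=\int\mathcal A^2$, and $Z(s)=0$ for $|s|>1/5$. It suffices to show that
\begin{equation}\label{e.Z}
Z(s)\le8\rho^2R(s)+Ce^{-k},\qquad|s|\le1/5 .
\end{equation}
Fix $s$ with $Z=Z(s)\ge e^{-k}$, and let $S=\{\mathcal A\ge Z/4\}$.

\smallskip\noindent\emph{Sifting.} For $z\in\TT^2$ let
$$a_1(x)=\mu_0(x)\varphi(x+s+z_1)\varphi(x+s+z_2),\qquad a_2(x)=\mu_0(x)\varphi(x+z_1)\varphi(x+z_2).$$
The mean over $z$ of $\iint a_1(x)a_2(x')[1-8\cdot1_{\TT\setminus S}(s+x-x')]$ is at least $Z^2/2$. Fix $z$ for which this value is reached. The probability densities $\mu_i=a_i/\|a_i\|_1$ are bounded by $e^D$, where $D=5k^2$. Moreover $\Upsilon(0)\ge7/8$, where
$$\Upsilon(t)=\int H(x+t)\mu_1(x)\,dx,\qquad H(x)=\int1_S(s+x-x')\mu_2(x')\,dx' .$$

\smallskip\noindent\emph{Almost periodicity.} Sample $n\sim D^3$ independent points $x'_l$ from $\mu_2$. By the Marcinkiewicz--Zygmund inequality, with probability at least $1/2$ the function $n^{-1}\sum_l1_S(s+\cdot-x'_l)$ is within $1/(100D)$ of $H$ in $L^D$. The successful samples form a set of measure at least $e^{-Dn}/2$ in $\TT^n$. By Fubini's theorem there is a point of $\TT^n$ whose translates by $(t,\dots,t)$ are successful for all $t$ in a set $Y$ with $|Y|\ge e^{-Dn}/2$. Thus $\|H(\cdot+t)-H\|_D\le1/(50D)$ for $t\in Y-Y$.

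Since $\|\mu_1\|_{D'}\le e$, translation by a sum of $D$ elements of $Y-Y$ changes $\Upsilon$ by at most $1/16$ uniformly. So $\Upsilon$ is uniformly within $1/16$ of the function with Fourier coefficients $\widehat\Upsilon|\widehat{\mu_Y}|^{2D}$. Also $\sum|\widehat\Upsilon|\le\|\mu_1\|_2\|\mu_2\|_2\le e^D$. The frequencies with $|\widehat{\mu_Y}|<1/2$ therefore contribute at most $e^D4^{-D}$ to that function. By Chang's lemma there are $O(D^4)$ integers $n_l$ such that
$$\Upsilon(t)\ge1/2\qquad\text{whenever }\max_l\|n_lt\|\le e^{-2D}.$$

\smallskip\noindent\emph{Comparison.} Let $\theta^*=(1,\theta,(n_l)_l)$, and let $\kappa$ be the probability density on $[-1/2,1/2)$ proportional to $(1-e^{3D}\|\theta^*t\|)_+$. The normalizing integral is at least $e^{-Ck^{10}}$. We have $\Upsilon(t-t')\ge1/2$ for $t,t'$ in the support of $\kappa$. Hence, for some $s_0\in s+B_0-B_0$,
$$\frac Z8\le\iint\mathcal A(s_0+t-t')\kappa(t)\kappa(t')\,dt\,dt'=\int(\varphi*\kappa)(x)(\varphi*\kappa)(x+s_0)\,dx .$$
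Applying \eqref{e.test} to $\nu\,\kappa(\cdot-x)$ gives $\varphi*\kappa\le\rho(\nu1_B)*\kappa+e^{-k}$. So the right side is at most $\rho^2\sup R(s_0+t-t')+3e^{-k}$. Finally, $\|\theta(s_0+t-t'-s)\|\le4e^{-3k}$, so this supremum is at most $R(s)+e^{-k}$. This proves \eqref{e.Z}.
\end{proof}

\begin{lemma}\label{l.tree}
Let $d$ be a large integer with $2^{m+1}\le e^d$, let $\cT$ be a tree with top $Q$, and let $U_1,U_2$ be cells of rank $d$. Suppose that $0\le f\le1_{Q\cap U_1}$, $0\le g\le1_{Q\cap U_2}$ and $|h|\le1$. Suppose that on every $I\in\cT$ the function $f$ is $(d^{33},\rho_1)$-spread and $g$ is $(d^{33},\rho_2)$-spread, where $\rho_i\ge e^{-d}$. Put $w_i(x)=e^{-d}+\max_{x\in I\in\cT}\<1_{U_i^+}\>_I$. Then
$$|\Lambda_\cT(f,g,h)|\lesssim d^{20}\sqrt N\,\rho_1\rho_2\int_Qw_1w_2 .$$
\end{lemma}

\begin{proof}
We may assume $\rho_i\le1$. For $I\in\cT$, spreadness gives
\begin{equation}\label{e.avg}
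\<f\>^*_I\le\rho_1\inf_Iw_1,\qquad\<g\>^*_I\le\rho_2\inf_Iw_2 .
\end{equation}
Let $\theta\in\R^{2d}$ list the frequencies of $U_1$ and $U_2$. Put $H=e^{d^4}$ and $\Xi=e^{d^7}$. For $\zeta>0$, let $V(\zeta)$ be the span of the $n\in\Z^{2d}$ with $|n|_\infty\le H$ and $|n\cdot\theta|\le\zeta$. This space increases with $\zeta$, so it changes at most $2d$ times.

\smallskip\noindent\emph{Case 1: lengths $|I|$ with $V(1/(\Xi|I|))\ne V(\Xi/|I|)$.} There are $O(d^8)$ such lengths. By Lemma~\ref{l.young} and \eqref{e.avg}, each contributes $O(\rho_1\rho_2\int_Qw_1w_2)$.

\smallskip\noindent\emph{Case 2: the other lengths.} Group them by the common value $V$ of the two spaces. This gives at most $2d+1$ ranges $[\ell_0,\ell_1]$ of consecutive lengths. Fix one of them, and let $\cT'$ be one of the trees into which $\cT$ splits on this range, with top $Q'$. By Lemma~\ref{l.young} and \eqref{e.avg} we may restrict $f,g,h$ to $Q'$. After a translation, $0\in Q'$. It suffices to prove that
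\begin{equation}\label{e.goal}
|\Lambda_{\cT'}(f,g,h)|\lesssim d^{19}\sqrt N\rho_1\rho_2|Q'|\inf_{Q'}w_1\inf_{Q'}w_2 .
\end{equation}

Let $\theta'$ be the orthogonal projection of $\theta$ onto $V^\perp$. Choose a basis of $V$ among the vectors defining $V(1/(\Xi\ell_1))$. Its Gram determinant is at least $1$, so
$$|\theta-\theta'|\le(2dH)^{2d}/(\Xi\ell_1)\le e^{-d^6}/\ell_1 .$$
Consequently, if $|n|_\infty\le H$, then $n\cdot\theta'$ is either $0$ or at least $\Xi/(2\ell_0)$ in modulus. Let $\GG$ be the closure of $\theta'\R$ in $\TT^{2d}$, with Haar probability measure. Approximating by Fej\'er means of degree at most $H$ in each variable, we obtain
\begin{equation}\label{e.equi}
\Big|\frac1{|I|}\int_I\Phi(\theta'x)\,dx-\int_\GG\Phi\Big|\le e^{-d^3}
\end{equation}
for every interval with $|I|\ge e^{-d}\ell_0$ and every $e^{2d}$-Lipschitz $\Phi:\TT^{2d}\to[0,1]$.

Let $\beta(\omega)=(1-10e^d\|\omega\|)_+$, let $\beta_3(\omega)=\int_\GG\beta(\omega-z)\beta(z)\,dz$, and let $\gamma=\int_\GG\beta_3^2$. By the pigeonhole principle, $\gamma\ge(\int_\GG\beta)^4\ge e^{-12d^2}$. For $z=(z_1,z_2)\in\GG^2$, define
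$$f_z=f\,\beta(\theta'x-z_1),\qquad g_z=g\,\beta(\theta'x-z_2),\qquad h_z=h\,\beta_3(2\theta'x-z_1-z_2).$$
Evaluate the three new factors at $x+s$, $x-s$ and $x$. Their product has integral exactly $\gamma$ over $\GG^2$. By \eqref{e.eta},
\begin{equation}\label{e.local}
\Lambda_{\cT'}(f,g,h)=\gamma^{-1}\int_{\GG^2}\Lambda_{\cT'}(f_z,g_z,h_z)\,dz .
\end{equation}

Let $\Omega_1\subset\TT^d$ define $U_1$. If $f_z\not\equiv0$, the first $d$ coordinates of $z_1$ lie within $e^{-d}/5$ of $\Omega_1$. Apply \eqref{e.equi} on $Q'$ to a Lipschitz majorant of this condition. It shows that such $z_1$ have measure at most $\<1_{U_1^+}\>_{Q'}+e^{-d^3}\le\inf_{Q'}w_1$. The same holds for $g_z$ and $z_2$.

Now fix $z$. Each $B\in\cB_m(\cT')$, formed inside $Q'$, lies in a member of $\cT'$ of length $2^{m+1}|B|$. Apply Lemma~\ref{l.sift} with $k=d^3$ and $\nu=\beta(\theta'x-z_1)$. By \eqref{e.equi}, the inner average there is $\beta_3(\theta's)+O(e^{-d^3})$, and its mean square is $O(\gamma)$. Treating $g_z$ likewise, and using \eqref{e.equi} for $h_z$, we get
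$$\|f_z\|_{U^2(B)}\lesssim\rho_1\gamma^{1/4},\qquad\|g_z\|_{U^2(B)}\lesssim\rho_2\gamma^{1/4},\qquad\<h_z\>_{2,Q'}\lesssim\gamma^{1/2}.$$
For each $v$, apply Lemma~\ref{l.lep} below with $M=e^{d^3}$. Its first hypothesis follows from \eqref{e.DT} and Lemma~\ref{l.shift}. By Lemma~\ref{l.size}(ii), its second holds with $A\lesssim d^{10}\rho_1\rho_2\gamma^{1/2}$. Since $M^{-10}\le\rho_1\rho_2\gamma$, we obtain
$$|\Lambda_{\cT'}(f_z,g_z,h_z)|\lesssim d^{19}\sqrt N\rho_1\rho_2\gamma|Q'| .$$
The factor $\gamma$ cancels in \eqref{e.local}, and \eqref{e.goal} follows.
\end{proof}

\section{A L\'epingle inequality for wave packets}\label{s.lep}

\begin{lemma}\label{l.lep}
Let $M\ge2^{m+1}$, and let $\Gamma_1,\Gamma_2$ be supported in $X(\cD(Q))$. Suppose that
\begin{align*}
\Gamma_i^*(\tau|Q|)&\le M\min(1,\tau^{-1/2}),&&\tau\ge0,\\
\Gamma_1^*(\tau|Q|)\Gamma_2^*(\tau|Q|)&\le A\tau^{-1/2},&&0<\tau\le M^{100}.
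\end{align*}
If $|h|\le1_Q$, $|c_j|\le1$ and $\Var c\le N$, then, with $2^j=\bar t$,
$$\Big|\int_X\Gamma_1\Gamma_2\,G_3(hc_j)\Big|\lesssim A\log^3M\Big(|Q|\int|h|^2\Var c\Big)^{1/2}+M^{-10}\sqrt N|Q| .$$
\end{lemma}

The proof is a change of time followed by a Rademacher--Menshov expansion, related to the argument of Christ and Kiselev \cite{CK}. No logarithm of $N$ is lost, and this is what gives the endpoint jump inequality.

\begin{proof}
We may assume $A\le M^2$. Split $h$ into $O(\log M)$ dyadic level sets and a remainder bounded by $M^{-20}$, and rescale each part. It then suffices to consider functions $h_j$ with $|h_j|\le1_Q$ and $\Var(h_j)\le N$, and to prove the bound
\begin{equation}\label{e.lepgoal}
A\log^2M\,(\mathfrak m|Q|)^{1/2}+M^{-10}\sqrt N|Q|,\qquad\mathfrak m=\int\Var(h_j).
\end{equation}
Put $A'=A\log M+M^{-40}$. Use the second hypothesis for $M^{-100}\le\tau\le M^{100}$, and the first for other $\tau$. Lemma~\ref{l.holder} and \eqref{e.DT} then give, for bounded $\varphi\in L^2$,
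\begin{equation}\label{e.static}
\int_X|\Gamma_1\Gamma_2G_3\varphi|\lesssim A'|Q|^{1/2}\|\varphi\|_2,\qquad\|\Gamma_1\Gamma_2\|_{L^2(X)}\lesssim A'|Q|^{1/2}.
\end{equation}

\smallskip\noindent\emph{The change of time.} For $I\in\cD(Q)$ write $h_I=h_j$, where $|I|=2^{m+j+8}$. Put $h_{\hat Q}=0$, and add one more generation of intervals, with $h_I=0$. Define
$$\Pi(I)=\sum_{I\subseteq J\subseteq Q}\<h_J-h_{\hat J}\>_J,\qquad\Pi(\hat Q)=0 .$$
Let $\Pi_\infty(x)$ be the largest value of $\Pi(I)$ with $x\in I$, so that $\int_Q\Pi_\infty\lesssim\mathfrak m$. For almost every $x\in Q$, let $\Theta(x,\cdot)$ be the piecewise linear function with $\Theta(x,0)=0$ and $\Theta(x,\Pi(I))=h_I(x)$ for $I\ni x$. Extend it by zero beyond $\Pi_\infty(x)$, and set $\Theta=0$ for $x\notin Q$. For almost every $\alpha>\Pi(\hat J)$,
\begin{equation}\label{e.speed}
\int_J|\partial_\alpha\Theta(x,\alpha)|\,dx\le|J| .
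\end{equation}
Indeed, the $I\subset J$ with $\Pi(\hat I)<\alpha<\Pi(I)$ are disjoint, and each contributes $|I|$.

We first replace $h_I$ by $\Theta(\cdot,\Pi(I))$ on $X(\{I\})$. The difference $e_I$ vanishes on $I$ and is bounded by $2$. For $J\supsetneq I$, \eqref{e.speed} gives
$$\int_J|e_I|\le\int_J|h_I-h_J|+(\Pi(I)-\Pi(J))|J| .$$
Sum this over the $I$ that lie $k$ generations below $J$. The result is at most $2^{k+1}$ times the integral over $J$ of the variation of $(h_j)$ across these $k$ generations. By Plancherel's theorem in $\eta$ and goodness,
$$\sum_I\int_{X(\{I\})}|G_3e_I|^2\lesssim\sum_I\sum_{I\subsetneq J\subseteq Q}\Big(\frac{|I|}{|J|}\Big)^{10}\int_J|e_I|\lesssim\mathfrak m .$$
By the second bound in \eqref{e.static}, this replacement costs $O(A'(\mathfrak m|Q|)^{1/2})$.

\smallskip\noindent\emph{The expansion.} For $l\ge0$ and $k\ge1$ let
$$\cL_{l,k}=\{I\in\cD(Q):(k-1)2^{-l}\le\Pi(I)<k2^{-l}\}.$$
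Put $h_{0,k}=\Theta(\cdot,k)$. For $l\ge1$, put $h_{l,k}=\Theta(\cdot,k2^{-l})-\Theta(\cdot,(k+1)2^{-l})$ if $k$ is odd, and $h_{l,k}=0$ if $k$ is even. By telescoping, $\Theta(\cdot,\Pi(I))$ is the sum over $l\ge0$ of the $h_{l,k}$ with $I\in\cL_{l,k}$. For every $l$,
\begin{equation}\label{e.energy}
\sum_k\|h_{l,k}\|_2^2\lesssim\mathfrak m\le N|Q| .
\end{equation}
For $l=0$ this follows from $\sum_k|\Theta(x,k)|^2\le\Pi_\infty(x)$. For $l\ge1$ it follows from the bounds on the size and the variation of $\Theta(x,\cdot)$.

Let $H_l=\sum_k1_{X(\cL_{l,k})}G_3h_{l,k}$. With independent random signs $\epsilon_k$,
\begin{equation}\label{e.random}
H_l=\mathbb E\Big[\Big(\sum_k\epsilon_k1_{X(\cL_{l,k})}\Big)G_3\Big(\sum_k\epsilon_kh_{l,k}\Big)\Big].
\end{equation}
So \eqref{e.static} and \eqref{e.energy} give $|\int\Gamma_1\Gamma_2H_l|\lesssim A'(\mathfrak m|Q|)^{1/2}$. We use this for $l\le100\log_2M$, and the total is bounded by \eqref{e.lepgoal}.

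\smallskip\noindent\emph{Large $l$.} Suppose that $\cL_{l,k}$ is nonempty and $B\in\cB(\cL_{l,k})$. Then $\Pi(\hat B)<k2^{-l}$, so $\<h_{l,k}\>_B\le2^{-l}$ by \eqref{e.speed}. By Lemma~\ref{l.size}(i), the $k$th term of $H_l$ has size $\lesssim\sigma:=(1+m)2^{m-l}$.

Fix a tent $\T$ of height $s$. The intervals $I$ for which $X(\{I\})$ meets $\T$ lie in $O(1)$ dyadic intervals $J\subset Q$ of length $O(2^ms)$. For each $k$, cover $\T\cap X(\cL_{l,k})$ by tents with the same frequency as $\T$, placed over the maximal members of $\cL_{l,k}$ inside these $J$. The resulting heights have sum, over all $k$, at most
$$C\sum_J\int_J\big(2+2^l(\Pi_\infty-\Pi(J))\big)\lesssim2^{l+m}Ns .$$
Therefore $\size_3(H_l)\lesssim\sigma(2^{l+m}N)^{1/2}\lesssim M^2\sqrt N2^{-l/2}$.

Choose a union $Y$ of tents of total height at most $2\cdot2^{l/3}|Q|$, outside which both $\Gamma_i$ have size $O(M2^{-l/6})$. Summing over the tents of $Y$,
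$$\int_Y|\Gamma_1\Gamma_2H_l|\lesssim M^4\sqrt N2^{-l/6}|Q| .$$
Outside $Y$ we use \eqref{e.random}, \eqref{e.energy}, \eqref{e.DT} and Lemma~\ref{l.holder}. They give the bound
$$C\sqrt N|Q|\int_0^\infty M^2\min(2^{-l/3},\tau^{-1})\tau^{-1/2}d\tau\lesssim M^2\sqrt N2^{-l/6}|Q| .$$
The sum over $l>100\log_2M$ is $O(M^{-10}\sqrt N|Q|)$, which proves \eqref{e.lepgoal}.
\end{proof}

To obtain \eqref{e.crude}, apply the lemma for each $v$. By \eqref{e.DT} and Lemma~\ref{l.shift} we may take $A\lesssim(1+m)^4$. Then integrate in $v$, using the Cauchy--Schwarz inequality and the last bound in \eqref{e.c}.

\section{Proof of Proposition~\ref{p.main}}

Throughout, $\lambda$ is large in terms of $P$. Put $L=61P$ and
$$d_1=\lceil100P\log\lambda\rceil,\qquad d_{a+1}=d_a^{33}\quad(a<2L),\qquad n=\lceil4L^2\lambda\rceil\lceil\log^2\lambda\rceil .$$
All the $d_a$ are bounded by a power of $\log\lambda$ depending on $P$, and $n\le\lambda\log^3\lambda$.

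We construct convex families $\cL_\bk$ and functions $f_\bk$, indexed by words $\bk$ of length at most $12P$ in the letters $1,\dots,n$. Let $f_\emptyset=f$. Let $\cL_\emptyset$ consist of the $I\in\cD(Q)$ such that $\<f\>_J\le\lambda\delta_1$ whenever $I\subseteq J\subseteq Q$. Put $\rho_j=2\lambda\delta_1(2/\lambda)^j$. Then $f_\emptyset$ has density at most $\rho_0$ over $\cL_\emptyset$.

Suppose that $\bk$ has length $j<12P$ and that $f_\bk$ has density at most $\rho_j$ over $\cL_\bk$. For $1\le a\le2L$ and $1\le l\le L$, apply Lemma~\ref{l.select} to $f_\bk$ on $\cL_\bk$, with rank $d_a$ and threshold $\lambda^l\rho_j$. Call this \emph{selection $(a,l)$}. It is empty when $l=L$, since $\lambda^L\rho_j\ge1$. Let $W_\bk$ be $2\rho_j1_Q$ plus the sum of the weights of all these selections.

Let $Z_I$ be the union of the sets $C_\iota$ with $I_\iota=I$, from all the selections. These sets have overlap at most $2L^2$. Lemma~\ref{l.layer} now gives the families $\cL_{\bk k}$ and the functions $f_{\bk k}$, with density at most $\rho_{j+1}$. This completes the construction. The total weight $W=\sum_\bk W_\bk$ satisfies
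$$\int W\le C_P\,d_{2L}\sum_{j<12P}n^j\rho_j|Q|\le\lambda^{3/2}\delta_1|Q| .$$

Do the same for $g$, with words of length at most $60P$, and mark the resulting objects with primes. Let $E$ be the union of the following three sets and their analogues for $g$:
\begin{itemize}
\item the union of the dyadic $I\subset Q$ with $\<f\>_I>\lambda\delta_1$;
\item the union over $\bk$ of the intervals in the $(n+1)$st layer of $\cL_\bk$;
\item the set $\{W>\lambda^{5/2}\delta_1\}$.
\end{itemize}
Each has measure at most $|Q|/\lambda$. For the second this follows from Lemma~\ref{l.layer}(ii), since $n^{60P}2^{-\log^2\lambda}$ is much smaller than $1/\lambda$.

Let $\cS$ consist of the members of $\cD(Q)$ not contained in $E$. By changing $\mathsf a$ we may assume $\cF=\cS$. Each $I\in\cS$ lies in $\cL_\bk$ for exactly one word $\bk$ of each length. On $X(\{I\})$ we write $f$ as the sum of the differences $f_\bk-f_{\bk k}$ along these words, plus the remainder $f_\bk$ of the longest word. We do the same for $g$.

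\smallskip\noindent\emph{The remainders.} The terms containing a remainder are
$$\sum_\bk\Lambda_{\cS\cap\cL_\bk}(f_\bk,g,h)+\sum_{\bk,\bk'}\Lambda_{\cS\cap\cL_\bk\cap\cL'_{\bk'}}(f-f_\bk,g_{\bk'},h),$$
where $\bk$ and $\bk'$ have lengths $12P$ and $60P$. Fix $v$. By Lemma~\ref{l.size}(i) and \eqref{e.disjoint},
$$\size_1\Big(\sum_\bk1_{X(\cL_\bk)}G_1^vf_\bk\Big)\lesssim n^{6P}(1+m)2^m\rho_{12P}\le\lambda^{-3P}.$$
In the same way, $\sum_{\bk'}1_{X(\cL'_{\bk'})}G_2^vg_{\bk'}$ has size at most $\lambda^{-27P}$.

By \eqref{e.DT}, \eqref{e.disjoint} and Lemma~\ref{l.shift}, each of the four factors in the first two positions has $\Gamma^*(\tau|Q|)\le\Gamma_0\min(1,\tau^{-1/2})$. Here $\Gamma_0\lesssim(1+m)^2$ for $G_2^vg$. For $\sum_\bk1_{X(\cL_\bk)}G_1^v(f-f_\bk)$ and for the remainder of $f$ we have $\Gamma_0\le\lambda^{13P}$. For the remainder of $g$ we have $\Gamma_0\le\lambda^{61P}$. So Lemma~\ref{l.lep} applies to both sums with $M=\lambda^{100P}$ and $A=\lambda^{-2P}$. Their contribution is at most $\lambda^{-P}\sqrt N|Q|\le\sqrt N\delta_1\delta_2|Q|$.

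\smallskip\noindent\emph{The main terms.} These are
\begin{equation}\label{e.mainterm}
\Lambda_{\cS\cap\cL_{\bk k}\cap\cL'_{\bk'k'}}(f_\bk-f_{\bk k},\ g_{\bk'}-g_{\bk'k'},\ h).
\end{equation}
Let $j,j'$ be the lengths of $\bk,\bk'$. The family in \eqref{e.mainterm} is convex. Let $\cT$ be one of its trees, with top $R$. By Lemma~\ref{l.young}, we may restrict the three functions to $R$ at a cost $O(\rho_j\rho'_{j'}|R|)$.

Say that $x\in R$ is \emph{caught} by selection $(a,l)$ if it lies in one of the sets $C_\iota$ of that selection with $I_\iota\supseteq R$. Let $l_a(x)$ be the largest $l$ such that $x$ is caught by some $(a',l)$ with $a'\le a$, or $0$ if there is none. Call the sequence $(l_a(x))_{a\le2L}$ the \emph{profile} of $x$. It is nondecreasing, with values in $[0,L-1]$. Split both functions according to their profiles. This produces $O_P(1)$ pairs.

For a given pair, the pigeonhole principle provides $a<2L$ such that neither profile changes from $a$ to $a+1$. Let $l$ be the value of the profile of the first function at $a$. Points of its support are not caught by $(a+1,l+1)$. By the definition of $f_{\bk k}$, they also avoid every $C_\iota$ with $I_\iota\in\cT\setminus\{R\}$. So, by Lemma~\ref{l.select}(i), this function is $(d_a^{33},\lambda^{l+1}\rho_j)$-spread on every $I\in\cT$.

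If $l\ge1$, all these points are caught by $(a',l)$, where $a'\le a$ is the first index at which the profile equals $l$. Split the function further by the sets $C_\iota$ of that selection. Each piece is supported in a cell $U_\iota$ of rank at most $d_a$. If $l=0$, keep a single piece and use the cell $\R$. Do the same with the second function.

Lemma~\ref{l.tree} applies to every pair of pieces, with $d=d_a$. To sum the resulting bounds, choose a point outside $E$ in each member of $\cS$. For $x\in Q$, let $x^*$ be the point chosen in the smallest member of $\cS$ that contains $x$. Every $I\in\cT$ that contains $x$ also contains $x^*$. Hence the sum of $\lambda^{l+1}\rho_jw_1(x)$ over the pieces of the first function is at most $\lambda W_\bk(x^*)$, and similarly for the second. The trees have disjoint tops, so \eqref{e.mainterm} is bounded in modulus by
$$C_P\,d_{2L}^{20}\,\lambda^2\sqrt N\int_QW_\bk(x^*)\,W'_{\bk'}(x^*)\,dx .$$
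Now sum over $k,k'\le n$ and over $\bk,\bk'$. Since $x^*\notin E$, the total is at most
$$C_P\,d_{2L}^{20}\,n^2\lambda^7\sqrt N\,\delta_1\delta_2|Q|\le\tfrac12\lambda^{10}\sqrt N\,\delta_1\delta_2|Q| .$$
Adding the remainders proves Proposition~\ref{p.main}. \qed

\end{document}
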